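# Beckman–Quarles theorems, classical and discrete, for targets of higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Call a map *unit-preserving* if it preserves the distance 1. We prove that:

(1) every unit-preserving map $\mathbb R^2\to\mathbb R^3$ is an isometry;

(2) every unit-preserving map $\mathbb R^n\to\mathbb R^m$ is an isometry if $n$ is large and $m\le1.16^n$, and an exponential bound cannot be avoided;

(3) in both cases, every distance is forced to within any $\varepsilon>0$ by a finite set;

(4) for an absolute $\kappa>0$ and $m\le(1+\kappa)n$, every algebraic distance is forced exactly by a finite set.

Beckman and Quarles [1] showed that unit-preserving maps $\mathbb R^n\to\mathbb R^n$, $n\ge2$, are isometries. Tyszka [15] found the discrete form: each algebraic distance is forced by a finite set. Later work such as [16] changes the field of the target but keeps its dimension. For larger targets, rigidity is known when a suitable second distance is preserved [2], and it fails for $\mathbb R^2\to\mathbb R^6$ [4]. We know of no earlier positive result for $m>n$ without an extra hypothesis. The case $\mathbb R^2\to\mathbb R^3$ is an open problem of Rassias, see [13].

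Theorem 1 extends the classical theorem and the approximate lemma of [15]. Theorem 2 extends the main theorem of [15]. We obtain exact finite forcing only in the smaller range of Theorem 2.

**Theorem 1.** *There is an absolute $c_0>0$ with the following property. Let $(n,m)=(2,3)$, or let*
$$n\ge6,\qquad n\le m\le c_0\,n^{-3/2}(\mathrm e/2)^{n/2}.$$
*Then every unit-preserving $f:\mathbb R^n\to\mathbb R^m$ is an isometry. Moreover, for $x,y\in\mathbb R^n$ and $\varepsilon>0$ there is a finite set containing $x,y$ on which every unit-preserving map to $\mathbb R^m$ preserves $|x-y|$ to within $\varepsilon$.*

*Proof.* The second assertion follows from the first by taking an ultralimit of counterexamples normalized by $f(x)=0$. Any two points lie in a hyperplane, so we may assume that $n=2k$. The argument has five parts.

## 1. Measurable models

Write $S(x)$ for the unit sphere about $x$. An *edge* is a pair $(x,x+u)$ with $|u|=1$, and edges carry the measure $dx\,d\sigma(u)$. Let $R\varphi(x)$ be the mean of $\varphi$ over $S(x)$. The operator $R$ maps $H^s$ to $H^{s+(n-1)/2}$.

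Let $E\subset\mathbb C$ be the discrete additive group of algebraic numbers and $K=\{u\in E:|u|=1\}$. Let $C\subset\widehat E$ consist of the characters that are continuous in the Euclidean topology. We use the following result.

**Haar rigidity** [12, Theorem 2.3]. *A $K$-invariant Borel probability measure on $\widehat E$ that vanishes on $C$ is Haar measure.*

The next lemma is a localized version of the transfer arguments for colourings in [12] and [9].

**Lemma 1.** *There is a measurable $h:\mathbb R^n\to\mathbb R^m$ such that $|h(x)-h(y)|=1$ on almost every edge and, for almost every $x$, $|h(x)-f(z)|\le2$ whenever $|x-z|<2$.*

*Proof.* Let $Z$ be the closed set of pairs $(x,p)$ with $|p-f(z)|\le2$ whenever $|x-z|<2$. It contains the graph of $f$. Put $G=\mathbb C^k\rtimes\mathbb T^k$. Let $X$ consist of the pairs $(g,\omega)$, where $g\in G$ and $\omega:E^k\to\mathbb R^m$ is unit-preserving with $(gv,\omega(v))\in Z$ for all $v$.

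The projection $X\to G$ is proper and onto. The solvable group $E^k\rtimes K^k$ acts on $X$ by composition on the right. By amenability, $X$ has an invariant Radon measure projecting to Haar measure. Let $\pi_v$, $v\in E^k$, be the translation operators on $L^2(X)$.

By Bochner's theorem, the spectral projection $\Pi$ for $C^k$ has as its range the vectors whose orbits are Euclidean-continuous. This range is closed under lattice operations and contains $C_c(G)$. Hence $\Pi$ is the conditional expectation onto a $\sigma$-algebra $\mathcal B$ for which $g$ is measurable.

Suppose $\Phi\in L^2(X)$ depends only on $(g0,\omega(0))$. Its spectral measure is $K^k$-invariant. Restrict it to the characters whose $j$-th coordinate is outside $C$ and whose other coordinates lie in any given Borel set. By Haar rigidity, the $j$-th marginal is then a multiple of Haar measure. Thus, for two such functions,
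$$\langle\pi_v\Phi,\Phi'\rangle=\langle\pi_v\Pi\Phi,\Pi\Phi'\rangle\quad\text{if all }v_j\ne0 .$$

Choose a $\mathcal B$-measurable point $p$ in the support of the conditional law of $\omega(0)$. Apply the identity to indicators of rational balls in $\mathbb R^m$ with no unit distance between them, multiplied by cutoffs in $g0$. It gives $|\pi_vp-p|=1$ almost everywhere, for a dense set of unit vectors $v$.

The orbit $v\mapsto\pi_vp$ extends continuously to $\mathbb C^k$ in $L^2_{\rm loc}$. Take a jointly measurable version. By Fubini's theorem, $h(gv)=\pi_vp(g,\omega)$ has the required properties for almost every $(g,\omega)$. ∎

If $h$ agrees almost everywhere with an isometry $I$, then $f(z)$ is within 2 of every point of $I(B(z,2))$, so $f(z)=I(z)$. It remains to study $h$, which is locally bounded.

## 2. Differentiability

Let $\mathcal S$ be the class of functions that agree almost everywhere with a $C^1$ function on each piece of some countable measurable partition. Their derivatives are well defined almost everywhere and obey the chain rule. Kernels and echelon bases can be formed piecewise within $\mathcal S$.

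Two measurable fields $P,Q$ of orthogonal projections of $\mathbb R^r$ form a *closed pair* if $\operatorname{im}P=\ker RQ$ and $\operatorname{im}Q=\ker RP$ almost everywhere. Then $P(x)Q(y)=0$ on almost every edge.

**Lemma 2.** *All iterated derivatives of a closed pair exist in $\mathcal S$, and they do not depend on the order of differentiation.*

*Proof. First derivatives.* Call a field $\alpha$-regular if it is $\alpha$-Hölder on countably many measurable sets covering almost everything. Both fields are 0-regular. Suppose $Q$ is $\alpha$-regular, where $\alpha\in\{0,\frac25,\frac45\}$, and put $\beta=\alpha+\frac25$ and $\gamma=\min(\beta,1)$. We show that $P$ is $\gamma$-regular. By symmetry and the theorems of Rademacher and Whitney, this gives $P,Q\in\mathcal S$.

Almost all of $\mathbb R^n$ is exhausted by compact sets $B$ on which $Q$ is $\alpha$-Hölder. Fix $B$ and $j\ge1$. Let $A$ be the set where $R(1_BQ)$ has kernel $\operatorname{im}P$ and no eigenvalue in $(0,1/j)$. Countably many such sets $A$ cover almost everything. Take a smooth $\chi$ with $\chi(0)=1$ that vanishes on $[1/(2j),\infty)$, and put
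$$M_v=R(1_{B\cap(B-v)}Q),\qquad M'_v=R\big(1_{B\cap(B-v)}Q(\cdot+v)\big)=M_{-v}(\cdot+v),$$
$$d_v=\chi(M_v')-\chi(M_v),\qquad \epsilon_v=R1_{B\setminus(B-v)}.$$
If $x\in A$ and $\epsilon_v(x)\le1/(2j)$, then $\chi(M_v(x))=P(x)$. Hence
$$P(x+v)-P(x)=d_v(x)\quad\text{if }x,x+v\in A\text{ and }\epsilon_v(x),\epsilon_{-v}(x+v)\le1/(2j).\tag1$$
In $L^\infty\cap H^{1/2}$ we have $M_v=O(1)$ and $M_v'-M_v=O(|v|^\alpha)$. Therefore
$$\|d_v(\cdot+w)-d_v\|_2=O(|v|^\alpha|w|^{1/2}).$$

Let $\delta\to0$ through powers of 2. "Most" will mean all but a proportion $o(1)$. Since $2\alpha+1>2\beta$, summation over $\delta$ shows that, for almost every $x$, the mean of $|d_v(x+w)-d_v(x)|^2$ over $v,w\in B_{20\delta}$ is $o(\delta^{2\beta})$.

By the density theorem, the mean of $\epsilon_v$ over $B_\delta$ is at most $RG_\delta$, for bounded functions $G_\delta\downarrow0$ almost everywhere. Taking Lebesgue points of all $RG_\delta$, we see that for almost every $x\in A$ the conditions in (1) hold at $(x+w,v)$ for most $v,w$. Fix such an $x$. Then
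$$P(x+w+v)-P(x+w)=d_v(x)+O(\delta^\beta)\quad\text{for most }v,w\in B_{20\delta}.$$

Every $v\in B_{2\delta}$ is a sum of two vectors for which this holds for most $w$. So there are matrices $L_\delta(v)$ such that, uniformly in $v\in B_{2\delta}$,
$$P(x+w+v)-P(x+w)=L_\delta(v)+O(\delta^\beta)\quad\text{for most }w\in B_{4\delta}.$$
Comparison at a common $w$ gives $L_\delta(2v)=2L_{\delta/2}(v)+O(\delta^\beta)$. Thus $\sup|L_{\delta/2}|\le\frac12\sup|L_\delta|+O(\delta^\beta)$, and $\sup|L_\delta|=O(\delta^\gamma)$.

It follows that $P$ is within $O(\delta^\gamma)$ of a constant on most of $B(x,\delta)$. These constants converge geometrically, and their limit is $P(x)$ at a Lebesgue point. Hence $|P-P(x)|\le C_x\delta^\gamma$ on most of $B(x,\delta)$. By overlapping two balls, $P$ is locally $\gamma$-Hölder on each set where $C_x$ and the rate of convergence are uniform.

*Higher derivatives.* Fix a direction $e$ and put
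$$\widehat U=\{(a,a'):a\in\operatorname{im}P,\ a'-(\partial_eP)a\in\operatorname{im}P\}.$$
Define $\widehat V$ from $Q$ in the same way. These are the spaces of values $(p,\partial_ep)$ of sections. Differentiation under translation shows that they are orthogonal on almost every edge for the pairing $a\cdot b'+a'\cdot b$.

Conversely, suppose $(a,a')$ annihilates $\widehat V(y)$ for almost all $y\in S(x)$. Testing against $(0,b)$ gives $a\in\operatorname{im}P(x)$. Subtracting $(a,(\partial_eP)a)$ then gives $(a,a')\in\widehat U(x)$. The same holds with the roles reversed. After interchanging the two halves of $\widehat V$, we therefore have a closed pair. It determines $\partial_eP$ and $\partial_eQ$ smoothly, so these belong to $\mathcal S$. Now iterate.

*Commutation.* Differentiate $P(x)Q(y)=0$ in two ways: by translation along $e$, and by moving $x$ in a direction $w\perp x-y$ with $y$ fixed. Doing this in both orders and subtracting gives $([\partial_w,\partial_e]P)(x)Q(y)=0$. The bivectors $w\wedge e$ span all bivectors. Thus each commutator $\mathcal D=[\partial_i,\partial_j]$ satisfies $(\mathcal DP)(1-P)=0$. As $\mathcal D$ is a derivation and $P=P^2=P^{\mathsf T}$, we get $\mathcal DP=0$. Apply this to all the closed pairs just constructed. ∎

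## 3. Rational types

On $\mathbb R^m\times\mathbb R\times\mathbb R$ consider the nondegenerate form
$$\langle(a,s,t),(a',s',t')\rangle=-2a\cdot a'+st'+s't-tt',$$
with matrix $J$. For $F(p)=(p,|p|^2,1)$ we have $\langle F(p),F(p')\rangle=|p-p'|^2-1$.

A *rational space* is a subspace $T$ of $\mathbb R(\xi)^{m+2}$. Its dimension is called its rank, and it has a value $T(x)$ at generic $x$. Write $T\perp T'$ if $\langle T(x),T'(y)\rangle=0$ on generic edges.

By exhaustion, almost all of $\mathbb R^n$ splits into countably many sets $A_i$ of positive measure, with distinct rational spaces $T_i$ such that:

- $F(h(x))\in T_i(x)$ on $A_i$;
- any rational space with this property on a subset of $A_i$ of positive measure contains $T_i$.

We call the $T_i$ *types*. Two types are *adjacent* if their sets are joined by a set of edges of positive measure.

**Proposition.** *Adjacent types are orthogonal.*

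Rationality theorems of this kind for smooth maps occur in [8] and [14], and we borrow their idea of differentiating along incidence varieties. We need two lemmas.

**Lemma 3.** *Let $(x,y)$ be an edge. Put $q=|\xi-\eta|^2-1$, $\mathcal O=\mathbb R[[\xi-x]]$ and $\mathcal O'=\mathbb R[[\eta-y]]$. Let $\mathbb M$ be the fraction field of $\mathbb R[[\xi-x,\eta-y]]/(q)$, and let $\mathbb K$ be its subfield generated over $\mathbb R$ by $\xi,\eta$. If $a_i\in\mathcal O$ are linearly independent over $\mathbb R(\xi)$, and $b_j\in\mathcal O'$ are linearly independent over $\mathbb R(\eta)$, then the products $a_ib_j$ are linearly independent over $\mathbb K$.*

*Proof.* We use twice that a Noetherian local ring embeds in its completion. First, the domain $\mathcal O[\eta]/(q)$ embeds in $\mathbb M$. Let $\mathbb L$ be its fraction field. Since this domain is free over $\mathcal O$ on monomials in $\eta$, the $a_i$ are independent over $\mathbb K$.

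It remains to show that the $b_j$ are independent over $\mathbb L$. Take a shortest relation $\sum\varphi_jb_j=0$, with $\varphi_1=1$. The derivations $(\xi_a-\eta_a)\partial_{\xi_b}-(\xi_b-\eta_b)\partial_{\xi_a}$ preserve $\mathbb L$ and kill $\mathcal O'$, so they kill every $\varphi=\varphi_j$. They span the directions along the fibres $\eta=\text{const}$, so $\varphi\in\operatorname{Frac}\mathcal O'$. We shall prove that $\varphi\in\mathbb R(\eta)$, a contradiction.

Introduce a second copy $\xi'$ of $\xi$. Put $q'=q(\xi',\eta)$ and $\mathcal O_2=\mathbb R[[\xi-x,\xi'-x]]$. Let $\mathbb M_2$ be the fraction field of the regular ring $\mathcal O_2[[\eta-y]]/(q,q')$. The two copies of $\varphi$ agree in $\mathbb M_2$. Write $\varphi=A/B$ with $A,B\in\mathcal O[\eta]$. Then
$$\Theta=A(\xi,\eta)B(\xi',\eta)-A(\xi',\eta)B(\xi,\eta)$$
vanishes in $\mathbb M_2$.

Invert $\Delta=(\xi_1-\xi_1')\big((\xi_1-\xi_1')^2+(\xi_2-\xi_2')^2\big)$. Eliminating $\eta_1$ by means of $q-q'$ leaves a quadratic in $\eta_2$ with invertible leading coefficient. Thus the quotient by $(q,q')$ is free on monomials in $\eta$ over any coefficient ring containing $\xi,\xi',\Delta^{-1}$. The quadratic is irreducible over $\operatorname{Frac}\mathcal O_2$. For $n=2$ this is because $|\xi-\xi'|^2(4-|\xi-\xi'|^2)$ is not a square.

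So $\mathcal O_2[\Delta^{-1}][\eta]/(q,q')$ is a domain, and it embeds in $\mathbb M_2$. Hence $\Theta$ vanishes in it. By freeness, $\Theta$ also vanishes in $(\mathcal O\otimes_{\mathbb R}\mathcal O)[\Delta^{-1}][\eta]/(q,q')$. A power of $\Delta$ therefore kills $\varphi\otimes1-1\otimes\varphi$ in $\mathbb L\otimes_{\mathbb R(\eta)}\mathbb L$. This ring is free over $\mathbb K\otimes_{\mathbb R(\eta)}\mathbb K$, which is a domain because the sphere is absolutely irreducible. Thus $\varphi\otimes1=1\otimes\varphi$, and $\varphi\in\mathbb R(\eta)$. ∎

A function in $\mathcal S$ with zero derivative can take uncountably many values. The next lemma deals with this difficulty.

**Lemma 4.** *Let $\ell$ be a matrix field in $\mathcal S$ with zero derivative, and let $p$ be a measurable vector field. Suppose $\ell(y)p(x)=0$ on a set of edges of positive measure. Then, for some fixed subspace $U_0$, we have $p(x)\in U_0$ and $\ell(y)U_0=0$ on a subset of positive measure.*

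*Proof.* Choose a subset $\mathcal E$ of positive measure and measurable subspaces $U(x)\ni p(x)$, of the largest possible constant dimension, with $\ell(y)U(x)=0$ on $\mathcal E$. Shrinking $\mathcal E$, assume that $\ell$ is bounded and that $U(x)$ is the graph of a matrix $W(x)$ in fixed coordinates. Let $\ell'$ be the block of $\ell$ acting on the dependent coordinates. Then
$$\ell'(y)(W(x')-W(x''))=0\quad\text{if }(x',y),(x'',y)\in\mathcal E.\tag2$$
Let $A$ be the set of $x$ for which $\Theta_x=\{u:(x,x+u)\in\mathcal E\}$ has positive measure. By maximality and measurable selection, almost every $x\in A$ has this property:

$(*)$ no nonzero vector is killed by $\ell_u:=\ell'(x+u)$ for a set of $u\in\Theta_x$ of positive measure.

It suffices to show that $W$ is constant on a subset of $A$ of positive measure. Suppose it is not. Fix $x\in A$ satisfying $(*)$ such that $u\mapsto\ell_u$ has zero derivative almost everywhere. Require also that $x$ be a Lebesgue point of the $L^1(\sigma)$-valued functions $1_{\Theta_x}$ and $1_{\Theta_x}\ell'(x+\cdot)$.

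Let $\delta_k\to0$, and let $\rho_k>0$ be a median of $|W(x')-W(x'')|$ over pairs in $B(x,\delta_k)$. Put $W_k(s)=(W(x+\delta_ks)-W(x_k))/\rho_k$, choosing $x_k$ so that $|W_k|\le1$ on half of the unit ball. If $u\perp s-s'$, the points $x+\delta_ks$ and $x+\delta_ks'$ have a common neighbour $x+u+O(\delta_k)$. So (2) gives
$$|\ell_u(W_k(s)-W_k(s'))|\le o(1)\,|W_k(s)-W_k(s')|$$
locally in measure on the triples $(s,s',u)$ with $u\in\Theta_x$ and $u\perp s-s'$.

Compactify the space of matrices by a sphere at infinity. Along a subsequence, $W_k$ generates a Young measure $\nu_s$, and the pairs generate $\nu_s\otimes\nu_{s'}$. The set $Y$ of $s$ for which $\nu_s$ charges finite matrices has positive measure.

Suppose that $s'+u^\perp$ meets $Y$ in positive $(n-1)$-measure for a set of $u\in\Theta_x$ of positive measure. For almost every such $s'$, the last inequality and $(*)$ force $\nu_{s'}$ to be a point mass at a finite matrix. Thus $Y$ is invariant under a set of translations of positive measure, so it is conull. It follows that $W_k\to W_\infty$ locally in measure. Moreover, for almost every $u\in\Theta_x$, the function $\ell_uW_\infty$ is constant on almost every hyperplane orthogonal to $u$.

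The limit is locally bounded. Indeed, for large $C$, at least half of these hyperplanes through any point of a given ball meet $\{|W_\infty|\le C\}$ in positive measure. By $(*)$ and compactness, the $\ell_u$ over any half of $\Theta_x$ are jointly injective, uniformly in that half.

A mollification $\widetilde W$ of $W_\infty$ satisfies $\ell_u\partial_t\widetilde W=0$ for $t\perp u$. Differentiating in $u$ gives also $\ell_u\partial_u\widetilde W=0$. By $(*)$, $\widetilde W$ is constant. Hence so is $W_\infty$, contrary to the choice of $\rho_k$. ∎

*Proof of the Proposition.* Write $F=F\circ h$. Let $Q$ project onto $\ker R(FF^{\mathsf T})$ and let $P$ project onto $\ker RQ$. This is a closed pair, with $F\in\operatorname{im}P$ and $JF\in\operatorname{im}Q$. The latter inclusion and the symmetry of $J$ give $J\operatorname{im}P\subset\operatorname{im}Q$. So $P(x)JP(y)=0$ on almost every edge.

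By Lemma 2, $P$ has a formal Taylor series $\widehat P_x$ at almost every $x$. Repeated differentiation along the manifold of edges gives $\widehat P_xJ\widehat P_y\equiv0\pmod q$. Let $\mathcal U_x$ be the smallest rational space whose extension to $\operatorname{Frac}\mathcal O$ contains the columns of $\widehat P_x$. By Lemma 3, $\mathcal U_x\perp\mathcal U_y$ on almost every edge.

The polynomial covectors of degree at most $d$ that annihilate $\widehat P_y$ have coefficient vectors $(a_\beta)$ determined by
$$\sum_\beta a_\beta\,\partial^\alpha(y^\beta P)(y)=0\quad\text{for all }\alpha.$$
Take their reduced echelon basis, piecewise in $y$. A derivative of a basis vector solves the same equations and has zero pivot entries, so it is zero. Consequently $\mathcal U_y$ has, piecewise, a polynomial basis whose coefficients have zero derivative.

Now restrict to edges from $A_i$ to $A_j$ on which these bases have bounded degrees. Apply Lemma 4, with $p(x)$ the coefficients of the basis of $\mathcal U_x$, and $\ell(y)$ the pairing with the basis of $\mathcal U_y$ modulo $q$. We obtain fixed rational spaces $T\perp T'$ containing $\mathcal U_x$ and $\mathcal U_y$ on a set of edges of positive measure. At generic endpoints of these edges, $F(x)\in T(x)$ and $F(y)\in T'(y)$. Hence $T_i\subset T$ and $T_j\subset T'$. ∎

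A type of rank one is spanned by $F(\varphi)$ for a rational map $\varphi$, which agrees with $h$ on the corresponding set. Part (b) below is a discrete analogue of the fact that rational curves of unit speed are straight [6].

**Lemma 5.** *(a) To each sum of types $T$ of rank at least 2 one can assign a unit vector $N(T)\in\mathbb R^m$ so that $T\perp T'$ implies $N(T)\cdot N(T')=0$.*

*(b) Suppose rational maps $\varphi,\psi$ satisfy $|\varphi(\xi)-\psi(\eta)|=1$ on generic edges. For a generic unit vector $a$ there are a linear map $A$ and vectors $p,p'$ such that, as $\tau\to\pm\infty$,*
$$\varphi(\xi+\tau a)=A(\xi+\tau a)+p+O(1/\tau),\qquad\psi(\xi+\tau a)=A(\xi+\tau a)+p'+O(1/\tau).$$
*We have $|Au+p-p'|=1$ for all unit $u$. If $p=p'$, then $\varphi=\psi$ is an isometry.*

*Proof.* (a) If $(0,1,0)\in T$, then $T$ is orthogonal to no type and $N(T)$ is arbitrary. Otherwise $T$ contains a polynomial vector $(d,s,0)$ with $d\ne0$. Fix one direction $a$, generic for these countably many vectors. Let $N(T)$ be the normalized value at $a$ of the top homogeneous part of $d$. For $T\perp T'$, compare leading coefficients in $d(\tau a)\cdot d'(\tau a+u)=0$.

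(b) Taking a common neighbour shows that $|\varphi(\xi)-\varphi(\xi')|\le2$ for $|\xi-\xi'|\le2$. The Laurent coefficients of $\varphi(\xi+\tau a)$ at infinity are polynomials in $\xi$. Those of positive powers of $\tau$ must therefore be constant, and the constant term must be affine. Shifting $\xi$ along $a$ gives the stated form. The edge equation gives the equality of the linear parts and $|Au+p-p'|=1$.

If $p=p'$, then $A$ is isometric. For generic $\xi$, consider the two-sided sequence that alternates between $\varphi(\xi+2ja)$ and $\psi(\xi+(2j+1)a)$. Its steps have length 1. So its component along $Aa$, minus the index, is nonincreasing. This quantity has equal limits at both ends, so every step equals $Aa$. Hence $\varphi(\xi)=A\xi+p$, and likewise for $\psi$. ∎

If $T_i\perp T_i$, Lemma 5 shows that $T_i$ has rank one and that $h$ agrees on $A_i$ with an isometry $I$. A part of $I(S(y))$ of positive measure has $I(y)$ as its only point at unit distance. Thus $\{h=I\}$ is closed under adjacency up to null sets, so it is conull, and we are done.

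From now on we assume that **no type is orthogonal to itself**, and derive a contradiction.

## 4. High dimensions

Let $n\ge6$. No type is adjacent to itself, so we can choose the last coordinate direction $e$ such that every $A_i\cap(A_i-e)$ is null.

On almost every vertical line, attach to each point the sum of the types that occur with positive length in a small interval about it. This sum stabilizes as the interval shrinks. If it had rank one throughout a segment of length 2, a single type would fill that segment, which is impossible.

We can therefore select measurably, for almost every $x'\in[0,L]^{n-1}$, a point $(x',t(x'))$ with $|t(x')|\le1$ whose sum has rank at least 2. Push Lebesgue measure forward to these points, and split the result as $\sum_T\nu_T$ according to the sum $T$. Functions in $H^1$ are continuous on almost every vertical line. The one-dimensional Sobolev inequality gives $\nu_T\in H^{-1}$, and hence $R\nu_T\in H^1$.

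We claim that
$$\int R\nu_T\,d\nu_{T'}=0\quad\text{unless }T\perp T'.\tag3$$
Let $T_j$ be a type not orthogonal to $T$. By the Proposition, $R1_{A_j}$ vanishes almost everywhere on each $A_i$ with $T_i\not\perp T_j$. Such sets accumulate vertically at $\nu_T$-almost every point. By continuity, $\int R1_{A_j}\,d\nu_T=0$. Thus the nonnegative function $R\nu_T$ vanishes almost everywhere on $A_j$. If $T\not\perp T'$, such sets $A_j$ accumulate vertically at $\nu_{T'}$-almost every point. A second use of continuity proves (3).

We finish with a matrix form of the Fourier bound of [11]. Put $\mu=\sum_TN(T)N(T)^{\mathsf T}\nu_T$. By (3) and Lemma 5(a),
$$\int\Omega(|\xi|)\,\|\widehat\mu(\xi)\|_{\rm HS}^2\,d\xi=0,\qquad\Omega(\rho)=\Gamma(\lambda+1)(2/\rho)^\lambda J_\lambda(\rho),\quad\lambda=\tfrac n2-1.$$
Since $J_\lambda>0$ on $(0,\lambda]$ and $|J_\lambda|\le1$, we have $\Omega(|\xi|)\ge-\eta(\xi_n)$, where
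$$\eta(\tau)=\Gamma(\lambda+1)\Big(\frac2{\max(\lambda,|\tau|)}\Big)^\lambda,\qquad\int\eta=O\big(n^{3/2}(2/\mathrm e)^{n/2}\big).$$
For each $\xi_n$, Plancherel's theorem gives $\int\|\widehat\mu\|_{\rm HS}^2\,d\xi'=V:=(2\pi L)^{n-1}$.

On the box $|\xi'|,|\xi_n|\le\frac12$ we have $\Omega\ge\frac12$ and $\|\widehat\mu\|_{\rm HS}^2\ge|\operatorname{tr}\widehat\mu|^2/m$. For fixed $\xi_n$, the trace is the Fourier transform of $1_{[0,L]^{n-1}}\mathrm e^{-i\xi_nt(x')}$, whose real part is at least $\frac34$ on the cube. Pair this function with the indicator of the cube, which has all but $o(1)$ of its Fourier mass in $|\xi'|\le\frac12$. For large $L$ we obtain $\int_{|\xi'|\le1/2}|\operatorname{tr}\widehat\mu|^2\,d\xi'\ge V/2$. Therefore
$$0\ge\frac V{4m}-V\int\eta ,$$
which is false in the stated range if $c_0$ is small.

## 5. The plane

Let $(n,m)=(2,3)$. Almost every edge lies in a triangle with pairwise adjacent types. So any two adjacent types have a common adjacent type.

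*Reduction to a colouring.* Suppose $T_i$ has rank at least 2. We claim that every adjacent $T_j$ is constant, that is, spanned by constant vectors.

Let $V_j(\xi)$ be the span of the values of $T_j$ on $S(\xi)$. If $T_j$ is not constant, then $\dim V_j(\xi)\ge3$ generically. In rank one this uses the independence of any three vectors $F(p)$. Hence $V_j(\xi)=T_i(\xi)^\perp$. Take $T_k$ adjacent to both types. If $T_k$ were constant, it would lie in $V_j(\xi)$ and be orthogonal to it, whereas $\langle F(p),F(p)\rangle=-1$. Thus also $V_k(\xi)=T_i(\xi)^\perp$. Since $T_j\perp T_k$, we get $T_j\subset T_i$. Then $T_j\perp T_j$, a contradiction.

For each type of rank at least 2, choose $p_i=h(x_i)$ with $x_i\in A_i$ generic. For a type of rank one, take $p_i$ from Lemma 5(b), using one direction $a$ for all types. A constant map gives its own value. We check that adjacent types satisfy $|p_i-p_j|=1$.

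This is clear if one of them has rank at least 2, or if their common linear part $A$ is zero. Otherwise a common adjacent type $T_k$ also has rank one. The equations $|Au+p_i-p_j|=1$ and their analogues show that $A$ has rank 2. They also show that $p_i,p_j,p_k$ are equidistant and lie on a line orthogonal to $\operatorname{im}A$. So these points coincide, and Lemma 5(b) gives $T_i=T_j$, a contradiction.

Putting $c=p_i$ on $A_i$, we obtain a measurable, countably valued $c:\mathbb R^2\to\mathbb R^3$ with $|c(x)-c(y)|=1$ on almost every edge. Call its values *colours*, and call two colours *adjacent* if they are at distance 1. Three colours have at most two common neighbours. The common neighbours of two colours $a,b$ lie on a circle $C_{ab}$ of squared radius $1-|a-b|^2/4$.

Call $\{a,b\}$ an *odd pair* if the colours on $C_{ab}$ contain an odd cycle. The radius is then $|1-\zeta|^{-1}$ for a root of unity $\zeta\ne1$ of odd order. Extend the 2-adic valuation to $\mathbb C$, and let $O$ be the ring of real numbers of nonnegative valuation. Thus
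$$1-|a-b|^2/4\ \text{ is a unit of }O\text{ for every odd pair}.\tag4$$

*Colours at a point.* Density arguments of the following kind go back to Falconer [5]. Related statements for five colours appear in [12].

Let $W(x)$ be the smallest subspace of $\mathbb R^5$ that contains $F(c)$ on a set of density one at $x$. It is spanned by vectors $F(p)$, and the colours $p$ with $F(p)\in W(x)$ are *the colours of $x$*. Only countably many spaces $W(x)$ occur. The set $D=\{x:\dim W(x)=1\}$ consists of the density points of the colour classes, and it is conull. We establish four facts.

**(A)** *If $w\in D$ and $x\in S(w)$, then $W(x)\perp W(w)$.*

Indeed, for $v$ in a set of density one at $x$, the circle $S(v)$ meets the class of $w$ in positive length.

**(B)** *On any circle $\gamma$, almost every $w$ satisfies $W(x)\perp W(w)$ for all $x\in S(w)$ off the normal to $\gamma$ at $w$.*

Take $w$ to be a point of linear density of $\{w'\in\gamma:W(w')=W(w)\}$. The unit circles about this set cover a set of density one at $x$. Apply (A) to the points of $D$ on them.

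**(C)** *Let $Z$ be a set of colours containing no odd cycle. There are only countably many $x$ for which almost every point of $S(x)$ has a colour in $Z$.*

Otherwise there are such points $x_k\to x$, with $x_k\ne x$ and $x$ also such a point. Split $Z$ into two independent classes. On each of these circles, choose measurably a colour in $Z$ at almost every point, and let $g=\pm1$ record its class. By (B), $g$ changes sign along almost every unit chord under consideration. In particular, $g(\theta+\pi/3)=-g(\theta)$ on $S(x)$.

Move by a unit chord from $S(x)$ to $S(x_k)$, continue by another to $S(x)$, and rotate back by $2\pi/3$. This diffeomorphism preserves $g$. In the $C^1$ norm it has the form
$$\theta\longmapsto\theta-\tfrac2{\sqrt3}\,(x_k-x)\cdot\mathrm e^{i(\theta+\pi/3)}+O(|x_k-x|^2).$$
Pass to a limiting direction of $x_k-x$. We get $\cos(\theta-\theta_0)\,g'=0$ as distributions, so $g$ is constant on two semicircles. This is a contradiction.

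By (B) and (C), almost every point of any circle has at most two colours.

**(D)** *Outside a set of zero length, the following holds. If a colour class has neither density 0 nor density 1 at $w$, there are radii $\delta_k\to0$ and an odd pair whose two colours together fill most of $B(w,\delta_k)$, each in a proportion bounded below.*

For $\varphi\in H^{1/2}_{\rm loc}$, the mean square oscillation on $B=B(w,\delta)$ is at most
$$C\delta^{-1}\iint_{B\times B}|\varphi(x)-\varphi(y)|^2|x-y|^{-3}\,dx\,dy.$$
By the Vitali covering lemma, this tends to zero outside a set of zero length. Apply this to all $\varphi_p=R1_{\{c=p\}}$.

Choose $\delta_k$ so that the proportion of the given class stays away from 0 and 1, and the mean of each $\varphi_p$ on $B(w,\delta_k)$ converges. Let $Z$ be the set of colours with positive limit. For each $p\in Z$, most of the disc has colours adjacent to $p$.

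The mean of $\varphi_p$ equals the average over $z\in S(w)$ of the proportion of $p$ in $B(z,\delta_k)$. Almost every $z$ has at most two colours, so almost every $z$ has a colour in $Z$. By (C), $Z$ has at least three elements, apart from countably many $w$. Thus exactly two colours fill most of the disc, and both are adjacent to all of $Z$. By (C) again, they form an odd pair apart from countably many $w$. This proves (D).

We also use the following fact from the proof of [7, 4.5.11]; see also [10, Section 5]. *For a measurable set and almost every line in a given direction, each segment that meets both the set and its complement in positive length contains a point where the set has neither density 0 nor density 1.* We call these *boundary points*. The fact applies in smooth local coordinates.

*Case 1: some unit circle $\gamma$ has positive length outside $D$.*

There is a set $I\subset\gamma$ of positive length whose points satisfy (B) and share two colours $a,b$. Put $C=C_{ab}$. For $x\in I$, all points of $S(x)$ except the two on the normal have all their colours on $C$. By (C), $\{a,b\}$ is an odd pair.

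Consider the arcs of the circles $S(x)$ at angles $0<\theta<\pi/2$ from the outer normal to $\gamma$. For almost every $x\in I$, almost every point of the arc is in $D$, and the colour along the arc is not constant. So the arc contains a boundary point $w$ of some class. As $I$ has positive length, we may choose $w$ outside any prescribed set of zero length. By (D), we obtain an odd pair $\{d,d'\}$ at $w$, and both colours lie on $C$.

These colours have a common neighbour on $C$. To see this, let $z_\pm\in S(x)$ be the points at angles $\theta\pm\pi/3$. If $\theta=\pi/3$, then $w$ lies on the circle of radius $\sqrt3$ concentric with $\gamma$. Apply (B) to that circle and to $z_+$.

Otherwise both $z_\pm$ have all their colours on $C$. Unit circles centred near $z_+$ and near $z_-$ cut $B(w,\delta_k)$ in two transversal families of nearly straight arcs. Suppose that, in both families, most circles missed one of the classes $d,d'$ up to zero length. The indicator of $d$ would then be asymptotically constant along both families, hence on the disc, contrary to (D). So, for one sign and along a subsequence, a fixed positive proportion of the centres in $B(z_\pm,2\delta_k)$ have colours adjacent to both $d$ and $d'$. Most centres have colours on $C$, which proves the assertion.

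If $\rho$ is the radius of $C$, the two consecutive unit chords give $|d-d'|^2=4-\rho^{-2}$. Therefore
$$\big(1-|a-b|^2/4\big)\big(1-|d-d'|^2/4\big)=\tfrac14,$$
contradicting (4).

*Case 2: almost every point of every unit circle lies in $D$.*

By (A) and (C), there is a countable set $\Sigma$ such that, for $x\notin\Sigma$:

- at least three colours occur with positive length on $S(x)$;
- either $x\in D$, or $x$ has exactly two colours and they form an odd pair.

For an ordered unit triangle $(p_1,p_2,p_3)$ in $\mathbb R^3$, let $\Lambda$ be the $O$-module generated by its sides and its unit normal $\mathbf n$. Its *invariant* is the pair $(\Lambda,\ p_2-p_1+2\Lambda)$. A cyclic shift of the vertices changes the invariant.

Suppose one vertex $p$ is replaced by $p'$, where $\{p,p'\}$ is an odd pair and the result is again a unit triangle. We show that the invariant is unchanged. The replacement is a rotation about the opposite side, through an angle $\beta$ with $3\sin^2(\beta/2)=|p-p'|^2\in4O$. Hence $\sin\beta\in4O$ and $\cos\beta-1\in8O$. If $\mathbf k\in\frac12\Lambda$ is the altitude vector to $p$, the changes in $p$ and $\mathbf n$ are
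$$(\cos\beta-1)\mathbf k+\tfrac{\sqrt3}2\sin\beta\;\mathbf n,\qquad(\cos\beta-1)\mathbf n-\tfrac2{\sqrt3}\sin\beta\;\mathbf k.$$
Both lie in $2\Lambda$. The new module is thus contained in $\Lambda$, and equals it by symmetry. So the invariant is preserved.

Through $c$, the invariant becomes a countably valued measurable function on the space of positively oriented unit triangles in the plane. The cyclic shift shows that it is not almost everywhere constant. Rotations about the three vertices generate all direct motions, so some level set fails to be invariant under rotation about one vertex. Hence this level set has a boundary point $(y,x,z)$, where $y$ is the centre of rotation. As $y$ may be chosen from a set of positive measure, we can require $y\in D$ and $x,z\notin\Sigma$.

Most nearby triangles are coloured by the colours of $y,x,z$, and at least two invariants occur among these triples. The colour of $y$ is adjacent to all colours of $x$ and $z$. By the invariance just proved, only one possibility remains: $x$ has colours $a,a'$, the point $z$ has colours $b,b'$, and the only adjacencies between them are $a\sim b$ and $a'\sim b'$.

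Put $u=z-x$. Choose three points of $D\cap S(x)$ with distinct colours, none equal to $x\pm u$. Let $H$ be the set of $v$ for which $S(v)$ contains points of $D$ with each of these three colours. By (A), all colours of points of $H$ belong to $\{a,a'\}$. Define $H'$ for $z$ in the same way.

For small $s$, take points $x_1,x_2\in D$ of colours $a,a'$, extremely close to $x$ compared with $s^2$. For $s\le t\le2s$, put $x_3(t)=x+tu^\perp$. Let $z_i(t)$ be the common neighbour of $x_i$ and $x_3(t)$ near $z$. As $x_i\to x$, this arc converges in $C^1$ to
$$x+\tfrac t2u^\perp+\sqrt{1-t^2/4}\;u.$$
So all three arcs have length comparable to $s$ and direction close to $u^\perp$. The unit circles centred on them sweep regions of area comparable to $s^2$ within $O(s)$ of the corresponding chosen density points. Consequently, for most $t$ we have $x_3(t)\in H$ and $z_1(t),z_2(t)\in H'$.

Apply (A) successively along the path $x_1,z_1,x_3,z_2,x_2$. Each point belongs to $D$, and the first four colours are $a,b,a,b$. This makes $b$ adjacent to $a'$, a contradiction. Theorem 1 is proved. ∎

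**Remark 1.** Send the colour classes of a proper colouring of $\mathbb R^n$ to the vertices of a regular unit simplex. This gives a non-isometric unit-preserving map into $\mathbb R^{\chi(\mathbb R^n)-1}$. By Davies's upper bound [3], the least target dimension admitting such a map therefore lies between $(\sqrt{\mathrm e/2}-o(1))^n$ and $(3\sqrt3/2+o(1))^n$. For the plane it is 4, 5 or 6.

**Theorem 2.** *There is an absolute $\kappa>0$ with the following property. If $n\ge2$, $n\le m\le(1+\kappa)n$, and $x,y\in\mathbb R^n$ are at algebraic distance, then there is a finite set $S_{xy}\subset\mathbb R^n$ containing $x,y$ such that every unit-preserving map $S_{xy}\to\mathbb R^m$ preserves $|x-y|$.*

*Proof.* The case $m=n$ is [15], so assume $m>n$. Then $n\ge1/\kappa$. If the assertion fails, an ultraproduct of counterexamples gives a unit-preserving $f:\mathbb R^n\to\mathbf k^m$ that changes $|x-y|$, where $\mathbf k$ is an ultrapower of $\mathbb R$. After a translation, its standard part is an isometry by Theorem 1. In particular, $f$ is injective.

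*Cross-polytopes.* Of the $n$ diagonals of a cross-polytope with unit edges, at most $m-n+2$ change length.

Indeed, let their images have midpoints $c_i$ and half-lengths $r_i>0$, and put $s_i=\frac12-r_i^2$. The image diagonals are orthogonal to one another and to all $c_i-c_j$. Also $|c_i-c_j|^2=s_i+s_j$ for $i\ne j$. Suppose $t\ge1$ of the $s_i$ are nonzero. The Gram matrix of the corresponding $t-1$ differences from one midpoint is a nonsingular diagonal matrix plus a matrix of rank at most one. Hence $t-2\le m-n$.

*An isometric planar lattice.* Let $\Lambda=\frac15\mathbb Z^2$. Its twelve unit vectors generate it. Suppose $f$ preserves the distance between $\lambda-u$ and $\lambda+u$ for all unit $u\in\Lambda$ and all $\lambda$ in a sufficiently large fixed box.

For unit $u,w\in\Lambda$, the vectors $f(\lambda+ju+w)-f(\lambda+ju)$, $j=-1,0,1$, then form an arithmetic progression on the unit sphere. So they are equal. It follows that $f$ is affine, and hence isometric, on a smaller box of side 2. Every point in a row adjoining such a box has three unit neighbours in the box, and these force its image. Thus $f$ is isometric on all of $\Lambda$.

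Each pair $\lambda\pm u$ is a long diagonal of a unit cube in $\mathbb R^4$. If all face diagonals of that cube are preserved, every face is mapped to a square, so the cube is mapped isometrically. There is therefore a fixed list of $N_0$ pairs at distance $\sqrt2$ in $\mathbb R^4$ whose preservation makes $f$ isometric on $\Lambda$.

Place copies of this list in $\lfloor n/4\rfloor$ mutually orthogonal subspaces. Average their translates over Følner sets of the group generated by all the midpoints. Copies of one pair, translated to a common midpoint, are diagonals of a cross-polytope. So the mean number of copies containing a changed pair is at most $N_0(m-n+2)+o(1)$. For small $\kappa$ this is less than $\lfloor n/4\rfloor$. Hence $f$ is isometric on a copy of $\Lambda$ in some plane $\Pi$.

*Propagation.* Take a lattice point as the origin and normalize $f(0)=0$. Let $I$ be the linear isometry of $\Pi$ given by $f|_\Lambda$. Say that $z\in\Pi^\perp$ *splits* if $f(z)$ is orthogonal to the image of $I$ and $f(\lambda+z)=I\lambda+f(z)$ for all $\lambda\in\Lambda$.

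Suppose $z$ splits and $|z'-z|=3/5$. The four neighbours $\lambda+z\pm\frac45e_j$ of $\lambda+z'$ force the tangential component of $f(\lambda+z')$ to be $I\lambda$. Unit steps in $\Lambda$ then force its normal component to be independent of $\lambda$. So $z'$ splits. As 0 splits, every point of $\Pi^\perp$ does.

Consequently $g=f|_{\Pi^\perp}$ preserves the distances $\sqrt{1-|\lambda|^2}$. These include $d=1/\sqrt5$ and $2d$. The arithmetic progression argument shows that $g$ is additive.

If $|v|=|v'|<d$, choose $w\perp v,v'$ with $|v|^2+|w|^2=d^2$. Then $|g(v)|^2=d^2-|g(w)|^2=|g(v')|^2$. Rational scaling and polarization give
$$g(v)\cdot g(v')=\psi(v\cdot v')$$
for an additive $\psi:\mathbb R\to\mathbf k$ with $\psi(1)=1$. If $\psi(t^2)\ne\psi(t)^2$, the vectors $g(e_i),g(te_i)$, for an orthonormal basis of $\Pi^\perp$, would span $2(n-2)>m$ dimensions. Thus $\psi$ is a field embedding. It is increasing, so it fixes the real algebraic numbers. Hence $f$ preserves all algebraic distances in $\Pi^\perp$.

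Finally, choose a plane $\Pi'\subset\Pi^\perp$ orthogonal to $x-y$. Place in it a copy of $\Lambda$ whose origin is the projection of $x$. The map $f$ is isometric on this lattice. Repeating the propagation, we find that $f$ preserves all algebraic distances in the orthogonal affine subspace through that origin. This subspace contains $x$ and $y$, a contradiction. ∎

**Remark 2.** The definability argument of [15, Remark 2] applies to any target dimension. So the algebraicity hypothesis in Theorem 2 is necessary.

**Conjecture.** The conclusion of Theorem 2 holds throughout the range of Theorem 1, and also for $m=n+1$ and every $n\ge2$.
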